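\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=2.7cm]{geometry}
\setlist[enumerate]{label=\normalfont(\roman*)}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\newtheorem{cons}[thm]{Construction}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
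\newcommand{\ii}{\mathrm{i}}
\newcommand{\KN}{\mathrm{KN}}
\renewcommand{\P}{\mathscr{P}}

\begin{document}
\title[Topological SYZ fibrations]{Topological SYZ fibrations on Gross--Siebert Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the topological form of the Strominger--Yau--Zaslow conjecture, in every dimension, for the Calabi--Yau manifolds which the Gross--Siebert algorithm produces from simple tropical manifolds. Each is homeomorphic to an explicit compactified torus bundle with a section, half-dimensional fibres, and discriminant of codimension two. When the mirror is also smooth, the two fibrations are dual and $\ZZ$-simple. In dimension three we recover Gross' semi-stable compactification. This proves the conjecture assumed by Prince in his construction of $14$ new topological types of Calabi--Yau threefolds with $b_2=1$.
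\end{abstract}
\maketitle

\section{Introduction}

The Strominger--Yau--Zaslow (SYZ) conjecture \cite{SYZ} predicts that mirror Calabi--Yau manifolds are fibred by dual tori over a common base. Gross \cite{G01} established its topological form for the quintic threefold, by compactifying a torus bundle and recognising the result using Wall's classification of $6$-manifolds. Torus fibrations on toric hypersurfaces were constructed by Zharkov \cite{Z00} and Ruan \cite{R00}, and Casta\~no-Bernard--Matessi \cite{CBM09} gave a symplectic version of Gross' compactification.

The \emph{Gross--Siebert program} \cite{GS06,GS10,GS11} gives a general setting for this question. A positive and simple polarised tropical manifold $(B,\P,\varphi)$ determines two objects. The first is a Calabi--Yau variety $X$, the general fibre of a toric degeneration. The second is the torus bundle $T^\star B_0/\breve\Lambda$ over the complement $B_0$ of the discriminant locus $\Delta\subset B$. Here $\Lambda$ and $\breve\Lambda$ are the local systems of integral vectors and covectors. It has been expected since the program began that the first object compactifies the second.

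Applications depend on this expectation. Prince \cite{P19} constructs tropical manifolds from $4$-dimensional reflexive polytopes, and finds $14$ new topological types with $b_2=1$ among their compactified torus bundles. To conclude that these are the types of Calabi--Yau threefolds, he assumes a comparison with the Kato--Nakayama space of the central fibre \cite[Conjecture~1.3]{P19}.

We prove the comparison in all dimensions. We call $B$ \emph{unimodular} if the local models of $X$ are smooth; see Definition~\ref{dfn:unimodular}. This is automatic if $\dim B\le3$. We always use trivial gluing data, and we write $\iota\colon B_0\to B$ for the inclusion.

\begin{thm}\label{thm:main}
Let $(B,\P,\varphi)$ be a closed, oriented, polarised tropical manifold of dimension $n\ge2$ which is positive, simple and unimodular. The general fibre $X$ of its Gross--Siebert smoothing is homeomorphic to the space $Y(B)$ of Construction~\ref{cons:YB}. The projection $f\colon Y(B)\to B$ has the following properties.
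\begin{enumerate}
\item Over $B_0$ it is isomorphic to $T^\star B_0/\breve\Lambda$, and the zero section extends over $B$.
\item Every fibre has dimension $n$, and is the quotient of an $n$-torus described in Proposition~\ref{pro:fibres}.
\item If the discrete Legendre transform of $B$ is also unimodular, then $R^kf_\star\ZZ\cong\iota_\star\bigwedge^k\Lambda$ for all $k$.
\end{enumerate}
\end{thm}

Property (iii) is \emph{$\ZZ$-simplicity}, the hypothesis under which Gross \cite{G98,G01} relates the cohomology of dual fibrations. The discrete Legendre transform preserves the pair $(B,\Delta)$ and exchanges $\Lambda$ with $\breve\Lambda$ \cite[\S1.4]{GS06}, so we obtain the following.

\begin{cor}\label{cor:mirror}
Suppose that $B$ and its discrete Legendre transform are both unimodular, and let $X$ and $\breve X$ be the corresponding mirror pair. There are $\ZZ$-simple torus fibrations $X\to B\leftarrow\breve X$, with sections and $n$-dimensional fibres, which are dual torus bundles away from the codimension two locus $\Delta$.
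\end{cor}

In dimension three a small change to finitely many fibres gives the fibrations used in \cite{G01,P19}.

\begin{thm}\label{thm:threefolds}
Let $B$ be as in Theorem~\ref{thm:main}, with $n=3$. Then $X$, and the Kato--Nakayama space with fixed phase, are homeomorphic to a topological semi-stable compactification of $T^\star B_0/\breve\Lambda$ in the sense of \cite[Theorem~2.1]{G01}, over which the zero section extends.
\end{thm}

Taking this compactification for the space $X(P,D)$ of \cite{P19} proves \cite[Conjecture~1.3]{P19}, with a homeomorphism in place of a homotopy equivalence. Hence the invariants computed in \cite[Theorem~1.4]{P19} are those of the Gross--Siebert smoothings, and the construction of the $14$ topological types is unconditional.

\begin{rem}
The closest earlier work is that of Ruddat--Zharkov. In \cite{RZ20} they announce a comparison of this kind, for a compactification built from their ober-tropical pair of pants \cite{RZ21}, and refer to a paper in preparation for the proof. They also credit unpublished notes of Gross and Siebert. We are not aware of a proof in the literature, even in dimension three. Our singular fibres and our method differ from theirs, and we do not use \cite{RZ21}. Arg\"uz \cite{A16,A20}, building on Nakayama--Ogus \cite{NO10}, identified $X$ with a Kato--Nakayama space and showed that it is a torus bundle away from a union of amoebas. This is our starting point. For $n\ge3$ these amoebas generally have codimension one in $B$.
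\end{rem}

The proof runs as follows. Locally $X$ is modelled on equations $y_0\cdots y_l=g(u)$, where $g=1+z_1+\dots+z_k$. We deform $g$ through continuous functions until its zero set $H$ becomes the phase tropical hypersurface of Viro and Mikhalkin \cite{M04}, which lies over $\Delta$. That $H$ keeps its topology in this limit is a substantial theorem of Kerr--Zharkov \cite{KZ18}, and a direct approach would need an ambient version compatible with all the toric strata.

We avoid this by choosing the deformation so that, up to and including the limit, the open set $\{|g|<1\}$ is explicitly the product of $H$ with a disc. Thus $H\times\CC$ is homeomorphic to an open subset of a fixed manifold. The local model is open in $H\times\CC^{l+1}$, so it inherits this property. The deformation is therefore a proper topological submersion, and a theorem of Siebenmann shows that it is trivial.

Our results are purely topological. We do not show that the fibrations can be made smooth or Lagrangian. Nor do we treat the orbifolds which arise when $B$ is not unimodular, or the question of whether the algorithm produces only finitely many topological types in each dimension.

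\section{Slab systems}

\subsection{Simple tropical manifolds}\label{sec:simple}

We follow the conventions of \cite[\S1]{GS11}, and assume that no cell is glued to itself. Thus a cell $\tau\in\P$ is the moment polytope of a stratum $X_\tau$ of the central fibre $X_0$. The letters $v$, $\rho$ and $\sigma$ always denote cells of dimension $0$, $n-1$ and $n$ respectively. We write $\tau^\circ$ for the relative interior of $\tau$ and $\Lambda_\tau$ for its lattice of tangent vectors, and set
\[
N_\tau:=\Hom(\Lambda_\tau,\RR),\qquad T_\tau:=\Hom(\Lambda_\tau,U(1)).
\]
The fan structure at $v$ identifies the lattices $\Lambda_\sigma$, for $\sigma\ni v$, with a single lattice $M_v$. We call this the \emph{chart at $v$}. If $v\in\tau$, the cells containing $\tau$ define a complete fan $\Sigma_\tau$ with lattice $Q_\tau:=M_v/\Lambda_\tau$, and this does not depend on $v$. Given $\nu\in M_v^\star$ and $\lambda\in U(1)$, we write $\lambda^\nu$ for the character $m\mapsto\lambda^{\langle\nu,m\rangle}$.

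Let $\rho$ be the common facet of $\sigma$ and $\sigma'$, and let $d_\rho$ be the primitive normal to $\rho$ which is positive on $\sigma$. The chart at $v\in\rho$ gives an isomorphism $\pi_v\colon\Lambda_\sigma\to\Lambda_{\sigma'}$. The monodromy is recorded by vectors $a_{\rho,v}\in\Lambda_\rho$ such that
\begin{equation}\label{eq:monodromy}
\pi_v(m)-\langle d_\rho,m\rangle\, a_{\rho,v}\quad\text{does not depend on }v.
\end{equation}
The set $A_\rho:=\{a_{\rho,v}:v\in\rho\}$ is the vertex set of the monodromy polytope of $\rho$. Positivity means that the normal cone of $\rho$ at $v$ lies in the normal cone of this polytope at $a_{\rho,v}$. A face $\tau$ of $\rho$ determines the face with vertex set $A_{\rho,\tau}:=\{a_{\rho,v}:v\in\tau\}$.

A point $b\in B$ has coordinates $(b_\tau)_{\tau\in\P}$ in the barycentric subdivision of $\P$, and its \emph{support} $\{\tau:b_\tau>0\}$ is a chain of cells. The \emph{dual cell} $\omega^\vee$ consists of the points supported on cells containing $\omega$. The discriminant locus is
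\[
\Delta=\bigcup\big\{\omega^\vee\cap\rho:\omega\subseteq\rho,\ |A_{\rho,\omega}|>1\big\}.
\]

Fix a cell $\tau$ and a vertex $v\in\tau$. Simplicity \cite[Definition~1.60]{GS06} provides a partition $R_0,R_1,\dots,R_q$ of the cells $\rho\supseteq\tau$, in which only $R_0$ may be empty, with the following properties.
\begin{itemize}[leftmargin=2.6em]
\item[(S1)] The set $A_{\rho,\tau}-a_{\rho,v}$ is $\{0\}$ if $\rho\in R_0$. For $i\ge1$ it is a set $A_i\ne\{0\}$ which does not depend on $\rho\in R_i$. The non-zero elements of $A_1,\dots,A_q$, listed together, are linearly independent.
\item[(S2)] For $i\ge1$ there is a convex piecewise linear function $\psi_i$ on $\Sigma_\tau$ whose slopes $\nu_{i,\sigma}\in Q_\tau^\star$ satisfy $\nu_{i,\sigma}-\nu_{i,\sigma'}=d_\rho$ across each $\rho\in R_i$, and agree across every other $\rho$. We normalise $\psi_i$ so that its set of slopes $\breve A_i$ contains $0$. The non-zero elements of $\breve A_1,\dots,\breve A_q$, listed together, are linearly independent.
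\end{itemize}
Given $I\subseteq\{1,\dots,q\}$, let $G_I\subseteq\Hom(Q_\tau,U(1))$ be the subtorus generated by the cocharacters in $\bigcup_{i\in I}\breve A_i$.

\begin{dfn}\label{dfn:unimodular}
We say that $B$ is \emph{unimodular} if, for every $\tau$, the non-zero elements of $\breve A_1,\dots,\breve A_q$ extend to a basis of $Q_\tau^\star$.
\end{dfn}

In this case $X$ is smooth; see \cite[Proposition~2.2]{GS10}. The discrete Legendre transform exchanges the sets $A_i$ and $\breve A_i$. If $n\le3$ then $q\le1$, and elementary simplices of dimension at most two are standard, so $B$ and its transform are both unimodular.

\subsection{The non-negative real locus}

The non-negative real locus of $X_0$ is the disjoint union of the spaces $N_\tau$, where $z^m$ takes the value $e^{\langle x,m\rangle}$ at $x\in N_\tau$. For $\omega\subseteq\tau$, let $C_{\omega\tau}\subseteq N_\tau$ be the outer normal cone of $\tau$ along $\omega$.

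\begin{lem}\label{lem:positive}
There is a homeomorphism from the non-negative real locus of $X_0$ to $B$ which takes $C_{\omega\tau}$ onto $\tau^\circ\cap\omega^\vee$ for all $\omega\subseteq\tau$.
\end{lem}

\begin{proof}
Let $D_\omega:=\bigcup_{\tau\supseteq\omega}C_{\omega\tau}$. Inside the affine open set of $X_0$ determined by $\omega$, this is the compact set of non-negative points at which every regular monomial is at most $1$. Monomials with exponent in $\Lambda_\omega$ equal $1$ on $D_\omega$, so we may index monomials by $m\in Q_\omega$.

Since $\varphi$ is strictly convex, it has a real representative on $\Sigma_\omega$ which is positive away from the origin. Scale $z^m$ by $r^{\varphi(m)}$, for $r\in[0,1]$. This exhibits $D_\omega$ as the cone, with apex $0\in N_\omega$, over the locus where some $z^m$ with $m\ne0$ equals $1$. That locus is $\bigcup_{\omega'\supsetneq\omega}D_{\omega'}$, and for $r>0$ the scaling preserves each $N_\tau$. Similarly $\omega^\vee$ is the cone over $\bigcup_{\omega'\supsetneq\omega}\omega'^\vee$, with apex the barycentre of $\omega$. The homeomorphism is obtained by coning, using descending induction on $\dim\omega$.
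\end{proof}

We fix this identification. The group $N_\tau$ now acts on the closed cell $\tau$ and preserves the interior of each face. The monomials $z^a$, for $a\in A_\rho$, define a toric morphism from $X_\rho$ to a projective space. On non-negative points it is given by continuous functions $\ell_a\colon\rho\to[0,1]$ with sum $1$. On a face $\tau$ we have $\ell_a=0$ for $a\notin A_{\rho,\tau}$, and the remaining functions are those defined in the same way by $A_{\rho,\tau}$. By Lemma~\ref{lem:positive}, if $\omega$ is the smallest cell in the support of $b\in\rho$, then
\begin{equation}\label{eq:largest}
\{a\in A_\rho:\ell_a(b)\text{ is maximal}\}=A_{\rho,\omega}.
\end{equation}

\subsection{Gluing tori along slabs}

\begin{dfn}
A \emph{slab system} $g$ is a collection of continuous functions $g_\rho\colon\rho\times T_\rho\to\CC$ with the following property. Set $g_{\rho,v}(b,\theta):=\theta(-a_{\rho,v})\,g_\rho(b,\theta)$. Given $v\in\tau$, there are functions $g_1,\dots,g_q$ on $\tau\times T_\tau$ such that, for all $b\in\tau$,
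\[
g_{\rho,v}(b,\theta)=1\ \text{ if }\rho\in R_0,\qquad g_{\rho,v}(b,\theta)=g_i(b,\theta|_{\Lambda_\tau})\ \text{ if }\rho\in R_i\text{ and }i\ge1.
\]
\end{dfn}

\begin{cons}\label{cons:glue}
Given a slab system $g$, let $Y(g)$ be the quotient of $\coprod_\sigma\sigma\times T_\sigma$ by the equivalence relation generated by the following \emph{crossings}. Let $b$ lie in the common facet $\rho$ of $\sigma$ and $\sigma'$, and use the chart at a vertex $v\in\rho$. We identify $(b,\theta)\in\sigma\times T_\sigma$ with $(b,\theta')\in\sigma'\times T_{\sigma'}$ if
\[
\theta=\theta'\lambda^{d_\rho}\quad\text{for some $\lambda\in U(1)$ such that}\quad g_{\rho,v}(b,\theta)=\lambda\,|g_{\rho,v}(b,\theta)|.
\]
By \eqref{eq:monodromy} this condition does not depend on $v$. Note that $\lambda$ is arbitrary where $g_\rho$ vanishes.
\end{cons}

\begin{lem}\label{lem:classes}
The space $Y(g)$ is compact and Hausdorff. Let $b\in\tau^\circ$ and $\sigma\supseteq\tau$. The fibre of $Y(g)\to B$ over $b$ is the quotient of $T_\sigma$ in which the class of $\theta$ is $G_I\cdot\theta$, where $I=\{i:g_i(b,\theta|_{\Lambda_\tau})=0\}$.
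\end{lem}

\begin{proof}
Work in the chart at a vertex of $\tau$. Crossings over $b$ preserve $\theta|_{\Lambda_\tau}$. Hence they preserve $I$, and the phase $\lambda_i$ of $g_i$ for each $i\notin I$. By (S2) they also preserve the class of $\theta\prod_{i\notin I}\lambda_i^{-\nu_{i,\sigma}}$ modulo $G_I$.

Conversely, any two maximal cells containing $\tau$ are joined by a sequence of crossings. If $\rho\in R_i$ with $i\in I$, then crossing $\rho$ and returning multiplies $\theta$ by $\lambda^{d_\rho}$ for an arbitrary $\lambda$. These circles generate $G_I$, which gives the description of the fibre. A bounded number of crossings suffices, and each is a closed relation on a compact space. So the equivalence relation is closed and $Y(g)$ is Hausdorff.
\end{proof}

\subsection{The Kato--Nakayama space}

Let $t\colon\cX\to\DD$ be the Gross--Siebert family \cite[Theorem~1.30]{GS11}, which is analytic by \cite[Theorem~4.4]{RS20}. For $x\in X_0$, let $\mathcal M_x$ be the group of germs of meromorphic functions on $\cX$ which are holomorphic and invertible away from $X_0$. The Kato--Nakayama space with phase $1$ is
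\[
X^{\KN}:=\big\{(x,\chi):\chi\in\Hom(\mathcal M_x,U(1)),\ \chi(t)=1,\ \chi(u)=u(x)/|u(x)|\text{ for }u\in\mathcal O_x^\times\big\}.
\]
It has the weakest topology for which $x$, and the values of $\chi$ on local sections, are continuous. In particular it is Hausdorff. We use three known facts.

\begin{itemize}[leftmargin=2.6em]
\item[(K1)] Let $m\in M_v$ satisfy $\langle d_\rho,m\rangle=1$. Near a general point of $X_\rho$ the family has an equation $yy'=ht^\kappa$. Here $y$ restricts to $z^m$ on $X_\sigma$, $y'$ restricts to $z^{-m}$ on $X_{\sigma'}$, and $h$ restricts on $X_\rho$ to $f_{\rho,v}:=\sum_{a\in A_\rho}z^{a-a_{\rho,v}}$. See \cite[\S1.2]{GS11} and \cite[Theorem~5.2]{GS06}.
\item[(K2)] Let $x$ lie in the open orbit of $X_\tau$, and let $I$ be the set of $i$ such that $\sum_{a\in A_i}z^a$ vanishes at $x$. Near $x$, and compatibly with the strata of $X_0$, the space $\cX$ is the product of a smooth germ with the toric variety of the monoid
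\[
\big\{(m,h_0,(h_i)_{i\in I})\in Q_\tau\oplus\ZZ\oplus\ZZ^I:h_0\ge\varphi(m),\ h_i\ge\psi_i(m)\big\},
\]
and $t$ is the monomial $(0,1,0)$. See \cite[\S2]{GS10}, in particular Theorem~2.6.
\item[(K3)] The Kato--Nakayama space with any fixed phase is homeomorphic to $X$. See \cite[Theorem~5.1]{NO10} and \cite{A16,A20}.
\end{itemize}

The functions $g^1_\rho(b,\theta):=\sum_{a\in A_\rho}\ell_a(b)\theta(a)$ form a slab system, and $g^1_{\rho,v}$ is a positive multiple of $f_{\rho,v}$. Away from the log singular locus, the following description is that of \cite{A16}.

\begin{pro}\label{pro:KN}
The space $X^{\KN}$ is homeomorphic to $Y(g^1)$.
\end{pro}

\begin{proof}
A point $(b,\theta)\in\sigma\times T_\sigma$ determines the point $x=\theta\cdot b$ of $X_\sigma$. Take an element of $\mathcal M_x$, divide it by the power of $t$ given by its order along $X_\sigma$, and restrict to $X_\sigma$. The result has the form $uz^m$ for a unit $u$. Assigning to it the phase $\theta(m)\,u(x)/|u(x)|$ defines a continuous map $h_\sigma\colon\sigma\times T_\sigma\to X^{\KN}$.

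Let $x$ and $I$ be as in (K2). In the toric model $\mathcal M_x$ is generated by units, together with those monomials which become invertible when $t$ is inverted. These satisfy $h_i=\psi_i(m)=-\psi_i(-m)$ for $i\in I$. So, modulo units and $t$, the group $\mathcal M_x$ is the lattice of $m\in Q_\tau$ annihilated by $\breve A_i$ for every $i\in I$. It follows that $h_\sigma$ maps onto the fibre over $x$, and that its fibres there are the orbits of $G_I$.

By (K1), the maps $h_\sigma$ respect the crossings at general points of each $X_\rho$. By continuity they respect every crossing at which $g^1_\rho\ne0$. Where $g^1_\rho=0$, continuity shows that they respect the crossing for at least one value of $\lambda$. The other values differ from this one by the action of $G_I$.

We obtain a continuous map $Y(g^1)\to X^{\KN}$, which is bijective by Lemma~\ref{lem:classes}. Its source is compact and its target is Hausdorff.
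\end{proof}

\section{Tropicalising the slab functions}

\subsection{A deformation of the sum}

Fix a finite set $A$. Given a non-zero vector $z\in\CC^A$, we write its non-zero coordinates as $z_a=e^{x_a}\theta_a$, where $x_a\in\RR$ and $\theta_a\in U(1)$.

\begin{cons}
For $s\in[0,1]$, let $w$ maximise the concave function
\begin{equation}\label{eq:objective}
\sum_a w_ax_a-s\sum_a w_a\log w_a-\frac{1-s}{2}\,\Big|\sum_a w_a\theta_a\Big|^2
\end{equation}
among probability vectors supported on $\{a:z_a\ne0\}$. We define
\[
F_s(z):=\sum_a w_a\theta_a.
\]
If $s>0$ the maximiser is unique. If $s=0$ it need not be, but $F_0(z)$ is well defined because $|\cdot|^2$ is strictly convex.
\end{cons}

The second term of \eqref{eq:objective} gives the usual dequantisation of the sum, as in \cite{M04}. The third is a proximal term in the sense of Moreau \cite{Mo65}; it keeps $F_s$ continuous at $s=0$. For $\zeta$ in the open unit disc $\DD$ and $\theta\in U(1)$, set
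\[
\beta_{s,\zeta}(\theta):=-(1-s)\re(\bar\zeta\theta)+s\log|1-\zeta\bar\theta|+\ii\arg(1-\zeta\bar\theta),
\]
using the principal value of the argument. The map $\theta\mapsto\theta e^{\ii\im\beta_{s,\zeta}(\theta)}=(\theta-\zeta)/|\theta-\zeta|$ is a homeomorphism of $U(1)$.

\begin{lem}\label{lem:F}
The function $F_s(z)$ is continuous in $(s,z)$, is unchanged by deleting zero coordinates, and satisfies $F_s(cz)=(c/|c|)F_s(z)$ for $c\in\CC^\times$. Moreover, the following hold.
\begin{enumerate}
\item $F_1(z)=\sum z_a/\sum|z_a|$.
\item $F_0(z)=0$ if and only if $0\in\conv\{\theta_a:x_a\text{ is maximal}\}$.
\item If $x_a$ is the only maximal coordinate, then $\re(\bar\theta_aF_0(z))>0$.
\item For $\zeta\in\DD$, we have $F_s(z)=\zeta$ if and only if $F_s\big((z_ae^{\beta_{s,\zeta}(\theta_a)})_{a\in A}\big)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(s_j,z_j)\to(s,z)$, and let $w$ be a limit of maximisers for $(s_j,z_j)$. A fixed maximiser for $(s,z)$ is admissible for all large $j$. Comparing with it shows that $w_a=0$ whenever $z_a=0$, and that $w$ is a maximiser for $(s,z)$. This gives continuity. The next two assertions are clear.

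Given $\zeta\in\CC$, set $x'_a:=x_a-(1-s)\re(\bar\zeta\theta_a)$. The last term of \eqref{eq:objective} is concave and differentiable, so we may replace it by its linearisation when testing for a maximum. Hence $F_s(z)=\zeta$ if and only if $\zeta=\sum w_a\theta_a$ for some maximiser $w$ of $\sum w_ax'_a-s\sum w_a\log w_a$. That is, $F_s(z)=\zeta$ if and only if
\begin{equation}\label{eq:level}
\sum_a e^{x'_a/s}(\theta_a-\zeta)=0\quad(s>0),\qquad
0\in\conv\{\theta_a-\zeta:x'_a\text{ is maximal}\}\quad(s=0).
\end{equation}
This proves (i) and (ii). The number $z_ae^{\beta_{s,\zeta}(\theta_a)}$ has modulus $e^{x'_a}|\theta_a-\zeta|^s$ and the same phase as $\theta_a-\zeta$, so (iv) also follows from \eqref{eq:level}.

In the situation of (iii), $\zeta:=F_0(z)$ is non-zero by (ii). The inequality $\sum_c w_cx'_c\ge x'_a$ reads $\sum_c w_cx_c-|\zeta|^2\ge x_a-\re(\bar\zeta\theta_a)$. Hence $\re(\bar\zeta\theta_a)\ge|\zeta|^2>0$.
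\end{proof}

\subsection{Inserting collars}

We next arrange that the slab functions are constant in the directions transverse to each cell. Given $b\in B$, list its support in increasing order, and divide its barycentric coordinates into a lower and an upper part, each of total mass $1/2$. Doubling these gives points $p(b)$ and $p'(b)$ respectively. The map $(p,p')$ is a homeomorphism
\begin{equation}\label{eq:handles}
B\longrightarrow\bigcup_{\tau\in\P}\tau\times\tau^\vee\subset B\times B,
\end{equation}
whose inverse takes a pair to its midpoint. This is the usual handle decomposition of a cell complex. The map $p$ takes each cell onto itself and preserves the smallest cell in the support, while $p'$ preserves the largest.

\begin{cons}\label{cons:YB}
For $s\in[0,1]$, define
\[
\tilde g^s_\rho(b,\theta):=F_s\Big(\big(\ell_a(p(b))\,\theta(a)\big)_{a\in A_\rho}\Big).
\]
This is a slab system by (S1) and Lemma~\ref{lem:F}. We set $Y(B):=Y(\tilde g^0)$, and write $f\colon Y(B)\to B$ for the projection. Performing Construction~\ref{cons:glue} for all $s$ at once gives a compact Hausdorff space $\cY$, with a map $\cY\to[0,1]$ whose fibres are the spaces $Y(\tilde g^s)$.
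\end{cons}

\begin{lem}\label{lem:collar}
The map $(b,\theta)\mapsto(p(b),\theta)$ induces a surjection $Y(\tilde g^1)\to Y(g^1)$ with contractible fibres.
\end{lem}

\begin{proof}
Since $\tilde g^1_\rho(b,\theta)=g^1_\rho(p(b),\theta)$, crossings map to crossings. Let $\xi\in Y(g^1)$ lie over $b\in\tau^\circ$. By \eqref{eq:handles}, its preimage consists of the classes of the points $((b+b')/2,\theta)$, where $(b,\theta)\in\sigma\times T_\sigma$ represents $\xi$ and $b'\in\tau^\vee\cap\sigma$.

Move $b'$ linearly to the barycentre of $\tau$, keeping $\theta$ fixed. A point of $\rho$ stays in $\rho$, and the value of $\tilde g^1_\rho$ does not change. So this homotopy respects crossings. When $b'$ reaches the barycentre, all the representatives of $\xi$ are identified.
\end{proof}

For each cell $\tau$, consider the open neighbourhood
\[
W_\tau:=\Big\{b\in B:b_\tau>0,\ \sum_{\tau'\supsetneq\tau}b_{\tau'}<\tfrac12\Big\}
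\]
of $\tau^\circ$. Let $r\colon W_\tau\to\tau^\circ$ be the retraction which moves the mass on cells $\tau'\supsetneq\tau$ to $\tau$. For each such $\tau'$, choose a vector $e_{\tau'}$ in the relative interior of the corresponding cone of $\Sigma_\tau$, and set $\mu(b):=\sum_{\tau'\supsetneq\tau}b_{\tau'}e_{\tau'}$.

The map $(r,\mu)$ is an open embedding of $W_\tau$ in $\tau^\circ\times(Q_\tau\otimes\RR)$, under which cells correspond to cones of $\Sigma_\tau$. Since $p=p\circ r$ on $W_\tau$, for $v\in\tau$ and $b\in W_\tau\cap\rho$ we have
\begin{equation}\label{eq:product}
\tilde g^s_{\rho,v}(b,\theta)=1\ \text{ if }\rho\in R_0,\qquad
\tilde g^s_{\rho,v}(b,\theta)=\tilde g^s_i\big(r(b),\theta|_{\Lambda_\tau}\big)\ \text{ if }\rho\in R_i\text{ and }i\ge1.
\end{equation}

\subsection{Local equations}

Fix $v\in\tau$, and set $U:=\tau^\circ\times T_\tau$. Write $\breve A_i=\{\nu_{i0},\dots,\nu_{il_i}\}$ with $\nu_{i0}=0$, and set $l_0:=n-\dim\tau-\sum_{i\ge1}l_i$.

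\begin{lem}\label{lem:equations}
The part of $\cY$ lying over $W_\tau$ is homeomorphic, over $[0,1]$, to an open subset of
\[
\big\{(s,u,y):u\in U,\ y_{ij}\in\CC,\ y_{i0}\cdots y_{il_i}=\tilde g^s_i(u)\text{ for }1\le i\le q\big\}\times(\RR\times U(1))^{l_0}.
\]
\end{lem}

\begin{proof}
By unimodularity we may extend the covectors $\nu_{ij}$, for $j\ge1$, to a basis of $Q_\tau^\star$. Choose a splitting $M_v=\Lambda_\tau\oplus Q_\tau$. A point of $(W_\tau\cap\sigma)\times T_\sigma$ is then a triple $(u,\mu,\vartheta)$, where $u\in U$, $\mu$ lies in the cone of $\sigma$, and $\vartheta\in Q_\tau^\star\otimes U(1)$. By \eqref{eq:product} the crossings make sense for all such triples, so we may allow $\mu$ to range over the whole cone.

Set $\mu_{ij}:=\langle\nu_{ij},\mu\rangle$. For $j\ge1$, let $\vartheta_{ij}$ be the coordinate of $\vartheta$ corresponding to $\nu_{ij}$, and define $\vartheta_{i0}$ by $\prod_j\vartheta_{ij}=1$. Write $\tilde g^s_i(u)=\lambda_i|\tilde g^s_i(u)|$, and let $c_i\ge\max_j\mu_{ij}$ be the unique solution of $\prod_j(c_i-\mu_{ij})=|\tilde g^s_i(u)|$. Define
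\[
y_{ij}:=\begin{cases}(c_i-\mu_{ij})\,\bar\vartheta_{ij}\,\lambda_i&\text{if }\nu_{ij}=\nu_{i,\sigma},\\ (c_i-\mu_{ij})\,\bar\vartheta_{ij}&\text{otherwise.}\end{cases}
\]
The remaining coordinates of $\mu$ and $\vartheta$ give the last factor. Since $\psi_i$ is convex, $\mu_{ij}$ is maximal when $\nu_{ij}=\nu_{i,\sigma}$. So the coordinate involving $\lambda_i$ vanishes when $\tilde g^s_i(u)=0$, and the map is continuous. Taking the disjoint union over $\sigma$, we obtain a proper surjection onto the space in the statement. It remains to identify its fibres.

A crossing of $\rho\in R_0$ changes nothing. Suppose that $\rho\in R_i$ and $d_\rho=\nu_{ij}-\nu_{ij'}$. Passing from $\sigma'$ to $\sigma$ multiplies $\vartheta_{ij}$ by $\lambda_i$ and divides $\vartheta_{ij'}$ by $\lambda_i$, which leaves $y$ unchanged. If $\tilde g^s_i(u)=0$, both of the coordinates involved vanish.

Conversely, the image determines $s$, $u$ and $\mu$. Given two points with the same image, use crossings to move them into the same $\sigma$. They then differ by an element of the torus generated by those $\nu_{ij}-\nu_{ij'}$ for which $\tilde g^s_i(u)=0$ and both $\mu_{ij}$ and $\mu_{ij'}$ are maximal. Each of these is a sum of terms $\pm d_\rho$, for cells $\rho\in R_i$ whose cones contain $\mu$. So the two points are equivalent.
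\end{proof}

Given $I\subseteq\{1,\dots,q\}$, define subsets of $[0,1]\times U$ by
\[
\cU_I:=\{(s,u):|\tilde g^s_i(u)|<1\text{ for }i\in I\},\qquad \cH_I:=\{(s,u):\tilde g^s_i(u)=0\text{ for }i\in I\}.
\]

\begin{lem}\label{lem:straighten}
There is a homeomorphism $\cU_I\to\DD^I\times\cH_I$ over $[0,1]$ whose first component is $(\tilde g^s_i)_{i\in I}$.
\end{lem}

\begin{proof}
The action of $N_\tau$ on $\tau$ preserves the interiors of faces. By \eqref{eq:handles}, the formula $h\ast b:=(h\cdot p(b)+p'(b))/2$ therefore defines a continuous action on $\tau^\circ$ for which $p$ is equivariant.

Using (S1), extend the non-zero elements of the sets $A_i$, for $i\in I$, to a basis of a sublattice $\Lambda'\subseteq\Lambda_\tau$ of finite index. Given $s\in[0,1]$, $\zeta\in\DD^I$ and $\theta\in T_\tau$, let $h\in\Hom(\Lambda_\tau,\CC)$ vanish on the added basis vectors and satisfy
\[
h(a)=\beta_{s,\zeta_i}(\theta(a))-\beta_{s,\zeta_i}(1)\qquad\text{for all }a\in A_i\text{ and }i\in I.
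\]
Define $E_{s,\zeta}\colon U\to U$ by $E_{s,\zeta}(b,\theta):=((\re h)\ast b,\ \theta e^{\ii\im h})$.

The second component induces a map of $\Hom(\Lambda',U(1))$ which is a product of homeomorphisms of circles. It commutes with the deck group of the finite covering $T_\tau\to\Hom(\Lambda',U(1))$, so it is a homeomorphism of $T_\tau$. Since $h$ does not depend on $b$, the map $E_{s,\zeta}$ is a homeomorphism. Both it and its inverse vary continuously with $(s,\zeta)$.

We have $\tilde g^s_i(b,\theta)=F_s(z)$, where $z=(\ell_a(p(b))\theta(a))_{a\in A_i}$. Up to a non-zero factor independent of $a$, the map $E_{s,\zeta}$ multiplies $z_a$ by $e^{\beta_{s,\zeta_i}(\theta(a))}$. By Lemma~\ref{lem:F}(iv), $\tilde g^s_i(u)=\zeta_i$ if and only if $\tilde g^s_i(E_{s,\zeta}(u))=0$. The required homeomorphism sends $(s,u)$ to $(\zeta,s,E_{s,\zeta}(u))$, where $\zeta=(\tilde g^s_i(u))_{i\in I}$.
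\end{proof}

\begin{pro}\label{pro:submersion}
Every point of $\cY$ has a neighbourhood which is homeomorphic, over $[0,1]$, to an open subset of $[0,1]\times\RR^{2n}$.
\end{pro}

\begin{proof}
Use Lemma~\ref{lem:equations}, and let $I$ be the set of $i$ such that $\tilde g^s_i(u)$ vanishes at the given point. For $i\notin I$ we may solve the $i$th equation for $y_{i0}$, which contributes a factor $(\CC^\times)^{l_i}$. By Lemma~\ref{lem:straighten}, the remaining equations only determine the coordinates on $\DD^I$. So the point has a neighbourhood homeomorphic to an open subset of
\[
\cH_I\times\prod_{i\in I}\CC^{l_i+1}\times\prod_{i\notin I}\CC^{l_i}\times\CC^{l_0}\;=\;(\cH_I\times\CC^I)\times\CC^{n-\dim\tau}.
\]
Now apply Lemma~\ref{lem:straighten} a second time. It gives $\cH_I\times\CC^I\cong\cH_I\times\DD^I\cong\cU_I$, which is open in $[0,1]\times U$. The manifold $U$ has dimension $2\dim\tau$, and all these maps preserve $s$.
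\end{proof}

\subsection{Proof of the homeomorphism}\label{sec:homeo}

We use two theorems from the topology of manifolds.
\begin{itemize}[leftmargin=2.6em]
\item[(T1)] A map from a compact Hausdorff space to $[0,1]$ which is locally modelled on the projection $[0,1]\times\RR^m\to[0,1]$ is a fibre bundle. See \cite[\S6]{S72b} or \cite[Essay~II, \S1]{KS77}.
\item[(T2)] A surjection with contractible fibres between closed topological $m$-manifolds, $m\ge4$, is a uniform limit of homeomorphisms. This is a case of the approximation theorem for cell-like maps, due to Siebenmann \cite{S72a} for $m\ge5$ and Quinn \cite{Q82} for $m=4$.
\end{itemize}

By Proposition~\ref{pro:submersion} and (T1), the spaces $Y(B)=Y(\tilde g^0)$ and $Y(\tilde g^1)$ are homeomorphic closed $2n$-manifolds. By (K3) and Proposition~\ref{pro:KN}, the space $Y(g^1)$ is homeomorphic to the manifold $X$. Lemma~\ref{lem:collar} and (T2) now give
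\[
X\;\cong\;X^{\KN}\;\cong\;Y(g^1)\;\cong\;Y(\tilde g^1)\;\cong\;Y(B).
\]
This is the first assertion of Theorem~\ref{thm:main}. \qed

\section{Topological analysis}

We now prove parts (i)--(iii) of Theorem~\ref{thm:main}. Throughout this section we write $g$ for $\tilde g^0$.

\subsection{The fibres}

Let $\omega$ and $\tau$ be the smallest and largest cells in the support of $b\in B$. Work in the chart at a vertex $v\in\omega$. With $A_i$ as in (S1), set $A_{i,\omega}:=A_{\rho,\omega}-a_{\rho,v}\subseteq A_i$ for any $\rho\in R_i$.

\begin{pro}\label{pro:fibres}
The fibre $f^{-1}(b)$ is the quotient of $\Hom(M_v,U(1))$ in which the class of $\theta$ is $G_{I(\theta)}\cdot\theta$, where
\[
I(\theta):=\big\{i:0\in\conv\{\theta(a):a\in A_{i,\omega}\}\big\}.
\]
It has dimension $n$, and it is a torus if $b\notin\Delta$.
\end{pro}

\begin{proof}
The smallest cell in the support of $p(b)$ is $\omega$. So the description follows from Lemma~\ref{lem:classes}, Lemma~\ref{lem:F}(ii) and \eqref{eq:largest}. The fibre is a finite union of torus bundles of dimension at most $n$ over semi-algebraic subsets of $T_\tau$, and $I(\theta)$ is empty near $\theta=1$. Hence it has dimension $n$. If $b\notin\Delta$, then every $A_{i,\omega}$ is $\{0\}$.
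\end{proof}

\subsection{The torus bundle}

\begin{pro}\label{pro:bundle}
The points $(b,1)\in\sigma\times T_\sigma$ define a section of $f$. There is a homeomorphism $f^{-1}(B_0)\to T^\star B_0/\breve\Lambda$ over $B_0$ which takes it to the zero section.
\end{pro}

\begin{proof}
The first claim holds because $g_\rho(b,1)=1$. The bundle $T^\star B_0/\breve\Lambda=\Hom(\Lambda,U(1))$ is also glued from the pieces $(\sigma\cap B_0)\times T_\sigma$. At a point $b\in\rho\cap v^\vee$, its gluing map is the identity in the chart at $v$. We must therefore absorb the factors $\lambda^{d_\rho}$.

The open sets $W'_\tau:=\{b\in W_\tau:r(b)\notin\Delta\}$ cover $B_0$. Let $(\chi_\tau)$ be a subordinate partition of unity. For $b\in W'_\tau$ and each $i$, exactly one element $a$ of $A_i$ maximises $\ell_a(p(b))$, and this element is locally constant in $b$. By Lemma~\ref{lem:F}(iii), the function $\theta(-a)\,g_i(r(b),\theta|_{\Lambda_\tau})$ has a continuous argument $\alpha_i(b,\theta)\in(-\pi/2,\pi/2)$. For $\sigma\supseteq\tau$, set
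\[
\gamma_{\tau,\sigma}(b,\theta):=\sum_{i=1}^q\alpha_i(b,\theta)\,\nu_{i,\sigma}.
\]
This real covector vanishes on $\Lambda_\tau$, and depends on $\theta$ only through $\theta|_{\Lambda_\tau}$. Define a map of $(\sigma\cap B_0)\times T_\sigma$ to itself by
\[
\Phi_\sigma(b,\theta):=\Big(b,\ \theta\exp\Big(-\ii\sum_\tau\chi_\tau(b)\,\gamma_{\tau,\sigma}(b,\theta)\Big)\Big).
\]
The cells with $\chi_\tau(b)>0$ lie in the support of $b$, so they form a chain $\tau_1\subset\dots\subset\tau_k$. From $\Phi_\sigma(b,\theta)$ we may solve successively for the restrictions of $\theta$ to $\Lambda_{\tau_1},\dots,\Lambda_{\tau_k},\Lambda_\sigma$. Hence $\Phi_\sigma$ is bijective on each fibre.

Suppose that $b\in\rho\cap v^\vee\cap B_0$, and let $\alpha$ be the principal argument of $g_{\rho,v}(b,\theta)$. The crossing at $b$ is $\theta=\theta'\exp(\ii\alpha d_\rho)$. Every $\tau$ with $\chi_\tau(b)>0$ satisfies $v\in\tau\subseteq\rho$. So $\theta$ and $\theta'$ agree on $\Lambda_\tau$, and (S2) and \eqref{eq:product} give
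\[
\gamma_{\tau,\sigma}(b,\theta)-\gamma_{\tau,\sigma'}(b,\theta')=\alpha d_\rho.
\]
Thus $\Phi_\sigma(b,\theta)=\Phi_{\sigma'}(b,\theta')$ in the chart at $v$. The maps $\Phi_\sigma$ therefore induce a proper continuous bijection $f^{-1}(B_0)\to T^\star B_0/\breve\Lambda$. It takes our section to the zero section, since $\alpha_i(b,1)=0$.
\end{proof}

\subsection{Simplicity of the fibration}

Assume now that the discrete Legendre transform of $B$ is also unimodular. Let
\[
C_k:=\{\theta\in U(1)^k:0\in\conv(1,\theta_1,\dots,\theta_k)\},
\]
and let $F_{k,l}$ be obtained from $T^k\times T^l$ by collapsing $\{\theta\}\times T^l$ to a point for each $\theta\in C_k$.

Fix $b$ as in Proposition~\ref{pro:fibres}. The two unimodularity conditions give a splitting $M_v=M'\oplus\bigoplus_i(L_i\oplus Q_i)$. Here $A_{i,\omega}\setminus\{0\}$ is a basis of $L_i$, of rank $k_i$. The set $\breve A_i\setminus\{0\}$ is a basis of $Q_i^\star$, and vanishes on the other summands. Hence
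\begin{equation}\label{eq:fibre}
f^{-1}(b)\cong\Hom(M',U(1))\times\prod_iF_{k_i,l_i}.
\end{equation}

\begin{pro}\label{pro:simple}
The natural map $R^kf_\star\ZZ\to\iota_\star\iota^\star R^kf_\star\ZZ=\iota_\star\bigwedge^k\Lambda$ is an isomorphism for all $k$.
\end{pro}

\begin{proof}
The stalk of $\iota_\star\bigwedge^\bullet\Lambda$ at $b$ is the subgroup of $\bigwedge^\bullet M_v$ fixed by the local monodromy. Taking the nearby fibre over a point in the interior of a maximal cell, the map on stalks is pullback along the quotient map $\Hom(M_v,U(1))\to f^{-1}(b)$. We must show that this pullback is injective, and that its image contains every invariant class.

Each edge of $\conv A_{i,\omega}$ comes from an edge of $\omega$, and each edge of $\conv\breve A_i$ comes from a cell $\rho\in R_i$. So the local monodromy includes the maps $m\mapsto m+\langle\nu,m\rangle a$ for all $a\in A_{i,\omega}$ and $\nu\in\breve A_i$. These involve one summand $L_i\oplus Q_i$ at a time. By \eqref{eq:fibre} and the K\"unneth formula, we may treat a single factor $F_{k,l}$ with $k\ge1$ and lattice $L\oplus Q$.

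A class $\xi$ is invariant if and only if $a\wedge(\nu\mathbin{\lrcorner}\xi)=0$ for all $a\in L$ and $\nu\in Q^\star$. So the invariant classes form the subgroup
\begin{equation}\label{eq:invariants}
\textstyle\bigwedge^\bullet L\ \oplus\ \big(\bigwedge^kL\otimes\bigwedge^{>0}Q\big).
\end{equation}
The complement $V$ of $C_k$ in $T^k$ is an open ball. Indeed, in angular coordinates it is the convex set $\{|t_j|<\pi,\ |t_j-t_{j'}|<\pi\text{ for all }j,j'\}$. The torus $T^k\times\{1\}$ is a retract of $F_{k,l}$, with complement $V\times(T^l\setminus\{1\})$. Therefore
\[
H^\bullet(F_{k,l},\ZZ)=H^\bullet(T^k,\ZZ)\oplus\big(H^k_c(V,\ZZ)\otimes\widetilde H^\bullet(T^l,\ZZ)\big).
\]
This group is free, and pullback maps it isomorphically onto \eqref{eq:invariants}.
\end{proof}

Propositions~\ref{pro:fibres}, \ref{pro:bundle} and \ref{pro:simple} complete the proof of Theorem~\ref{thm:main}, and hence of Corollary~\ref{cor:mirror}.

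\begin{eg}
The space $F_{1,1}$ is a pinched torus. In dimension three the singular fibres are $F_{1,1}\times S^1$, $F_{1,2}$ and $F_{2,1}$. In dimension four the fibres with no circle factor are $F_{1,3}$, $F_{2,2}$, $F_{3,1}$ and $F_{1,1}\times F_{1,1}$. Passing to the mirror exchanges $F_{k,l}$ with $F_{l,k}$.

For $k,l\ge1$ we have $\chi(F_{k,l})=\chi(C_k)=(-1)^{k+1}$. A fibre \eqref{eq:fibre} with no circle factor can only lie over a barycentre. Hence
\[
\chi(X)=\sum_\tau(-1)^{\dim\tau+q(\tau)},
\]
where $q(\tau)$ is the integer $q$ of \S\ref{sec:simple}. The sum runs over those cells for which the sets $A_i$ span $\Lambda_\tau$ and the sets $\breve A_i$ span $Q_\tau^\star$. For $n=3$ this is the number of positive vertices minus the number of negative vertices.
\end{eg}

\section{Semi-stable compactifications of threefolds}

Let $n=3$, so that $\Delta$ is a trivalent graph. We recall the three local models of \cite[\S2]{G01}; see also \cite[\S2]{CBM09}. In each case the base is a ball $D\subset B$.
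\begin{enumerate}
\item \emph{Generic.} Let $S\subset D\times T^2$ be the product of an edge of $\Delta$ with a linear circle. Take a circle bundle on the complement of $S$ which is trivial on a general fibre $T^2$, and has Euler number $\pm1$ on a sphere linking $S$. Add a copy of $S$, so that the map to $D\times T^2$ becomes proper. This compactification is unique, and it is a manifold \cite[Proposition~2.5]{G01}.
\item \emph{Negative.} Perform the same construction with a pair of pants $S$, which has circle fibres over three edges of $\Delta$ and a figure eight over their common vertex.
\item \emph{Positive.} Take a $T^2$-action with orbit space $D\times S^1$, free away from $\Delta\times\{\mathrm{pt}\}$. Near this graph it is modelled on the action of the diagonal torus of $SU(3)$ on $\CC^3$.
\end{enumerate}
A \emph{topological semi-stable compactification} of $T^\star B_0/\breve\Lambda$ is an extension over $B$ which has one of these forms near each point of $\Delta$.

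\begin{proof}[Proof of Theorem~\ref{thm:threefolds}]
Each point of $\Delta$ lies in the interior of a cell $\tau$ of dimension $1$ or $2$, and there $q=1$. Lemma~\ref{lem:equations} describes $Y(B)$ by one equation $y_0\cdots y_l=g_1(u)$, where $l\in\{1,2\}$.

Suppose first that $A_{1,\omega}$ has two elements. By Proposition~\ref{pro:fibres}, the zero set of $g_1$ is locally a point if $\dim\tau=1$, and the product of an arc with a linear circle if $\dim\tau=2$. By Lemma~\ref{lem:straighten}, near this set $g_1$ is a projection to $\CC$. So we have the generic model if $l=1$, and the positive model if $l=2$.

It remains to consider the barycentre $b_0$ of a $2$-dimensional cell $\rho$ with $|A_\rho|=3$. Over a small ball $D$ around $b_0$, the space $Y(B)$ has a circle action with orbit space $D\times T_\rho$. The action is free away from its fixed locus $S_0$.

Identify $T_\rho$ with the square $[-\pi,\pi]^2$ with opposite sides glued, and let $E$ be the figure eight given by the boundary of the square. By Proposition~\ref{pro:fibres}, the fibres of $S_0$ over the three edges of $\Delta$ are the circles
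\[
t_1=\pi,\qquad t_2=\pi,\qquad |t_1-t_2|=\pi.
\]
Its fibre over $b_0$ is $C_2$, which is the union of $E$ with the two corner triangles $|t_1-t_2|\ge\pi$. The complement of $C_2$ is an open hexagon.

Let $\kappa$ be the map of the square which stretches this hexagon radially onto the open square, and projects the corner triangles radially to the boundary. It fixes the boundary, so it descends to $T_\rho$, where its fibres are points and arcs. Choose a piecewise linear function $\delta\colon D\to[0,1]$ which vanishes only at $b_0$, and define
\[
K(b,t):=\big(b,\ (1-\delta(b))\,\kappa(t)+\delta(b)\,t\big).
\]
The map $K$ takes the complement of $S_0$ homeomorphically onto the complement of $S:=K(S_0)$. Over two edges of $\Delta$, the set $S$ consists of the cylinders on the two circles of $E$. Over the third it is a cylinder whose circles converge to $E$, and its fibre over $b_0$ is $E$. Thus $S$ is the pair of pants of the negative model. It is locally flat, being a semi-algebraic submanifold of codimension three.

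For each such $b_0$, collapse the arcs in $S_0\subset Y(B)$ which are contracted by $K$, and call the resulting space $Y'$. Over $D$, the space $Y'$ maps properly to $D\times T_\rho$. This map is bijective over $S$, and is a circle bundle elsewhere. Its Euler number on a sphere linking $S$ is $\pm1$, as we see over the edges of $\Delta$. Hence $Y'$ has the negative model over $D$. Since we have only changed the fibres over the points $b_0$, Proposition~\ref{pro:bundle} shows that $Y'$ is a topological semi-stable compactification over which the zero section extends.

Finally, $Y(B)\to Y'$ is a surjection of closed $6$-manifolds whose fibres are points and arcs. By (T2) and \S\ref{sec:homeo}, we have $Y'\cong Y(B)\cong X^{\KN}\cong X$.
\end{proof}

\begin{rem}
The construction in \cite[Theorem~2.1]{G01} involves auxiliary choices. The proof above makes one such choice, and we have not shown that all choices give homeomorphic spaces. The space $X(P,D)$ of \cite{P19} is specified only by the conclusion of that theorem; see \cite[Theorem~4.1]{P19}. We may therefore take it to be $Y'$.
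\end{rem}

\end{document}
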